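\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\Qb{\overline{\mathbb Q}}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\dR{\mathrm{dR}}
\def\Fr{\mathrm{Fr}}
\def\Ver{\mathrm{Ver}}
\def\Nrd{\operatorname{Nrd}}
\def\1{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Transcendental values of the $p$-adic gamma function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Morita's $p$-adic gamma function is transcendental at almost all rational points. If $p$ is an odd prime, $p\nmid N$ and $N\nmid p-1$, then only $O(N^{1/2+\varepsilon})$ of the numbers $\Gamma_p(a/N)$ with $0<a<N$ and $(a,N)=1$ can be algebraic. We deduce this from an exact criterion for a quotient of two $p$-adic beta values to be algebraic. For example, when $p\neq 7$,
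$$
\frac{\Gamma_p(\frac17)\Gamma_p(\frac37)}{\Gamma_p(\frac27)^2}
$$
is algebraic if and only if $p\equiv1\pmod 7$. The proof uses an auxiliary function that vanishes on a Hecke orbit whose level has many prime factors.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime. Morita's \emph{$p$-adic gamma function} \cite{Mo} is the continuous function on $\Z_p$ determined by
$$
\Gamma_p(n)=(-1)^n\prod_{0<j<n,\ p\nmid j}j,\qquad n=1,2,3,\ldots.
$$
We fix embeddings $\Qb\subset\Qb_p\subset\C_p$, and write $x\sim y$ if $x/y\in\Qb^\times$. For rational $x\in\Z_p$, the recurrence and reflection formulas give
\begin{equation}\label{reflection}
\Gamma_p(x+1)\sim\Gamma_p(x),\qquad \Gamma_p(x)\Gamma_p(-x)\sim1.
\end{equation}
If $p\nmid N$ and $f$ is the order of $p$ modulo $N$, then the Gross--Koblitz formula for Gauss sums \cite{GK} shows that
\begin{equation}\label{GrossKoblitz}
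\prod_{j=0}^{f-1}\Gamma_p\bigg(\frac{p^ja}{N}\bigg)\sim1.
\end{equation}
In particular, $\Gamma_p(a/N)$ is algebraic when $N$ divides $p-1$. One expects the converse to hold for every reduced fraction $a/N$. This is a prediction, for the Fermat curves, of the $p$-adic period conjecture of Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF}, which grew out of questions of Andr\'e \cite[I.5.3]{An03}.

Much is known for the classical gamma function. Schneider \cite{Sc} proved the transcendence of $B(x,y)$ for rational $x,y$ with $x,y,x+y\notin\Z$. Wolfart and W\"ustholz \cite{WW} determined the linear relations among these values, and Chudnovsky \cite{Ch} proved that $\Gamma(1/3)$ and $\Gamma(1/4)$ are transcendental. Very recently, OpenAI has announced general algebraic independence theorems for complex periods (see \cite{Li}) and the $p$-adic Schanuel conjecture (see \cite[\S1]{Ble}). As reported there, these results do not concern $\Gamma_p$, and we do not use them. Over function fields, the $v$-adic arithmetic gamma values were treated by Chang, Wei and Yu \cite{CWY}. For Morita's function at rational points, we know of no transcendence theorem in the literature.

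We shall prove the converse of the Gross--Koblitz theorem for almost all numerators.

\begin{theorem}\label{almostall}
For each $\varepsilon>0$ there is a constant $c(\varepsilon)$ with the following property. Suppose that $p\nmid N$ and $N\nmid p-1$. Then for every $y\in\C_p^\times$,
$$
\#\big\{0<a<N:\ (a,N)=1,\ \Gamma_p(a/N)\sim y\big\}\leq c(\varepsilon)N^{\frac12+\varepsilon}.
$$
If $N$ is prime, the right side may be replaced by $6\sqrt N$.
\end{theorem}

For example, fix $p$ and take $y=1$. There are $\gg Q^2$ fractions in $(0,1)\cap\Z_p$ with denominator at most $Q$, and $\Gamma_p$ is transcendental at all but $O_{p,\varepsilon}(Q^{3/2+\varepsilon})$ of them. We do not prove that the exceptional set is empty.

Here is an outline of the proof. A large set of residues contains many solutions of $a_1+a_2\equiv a_3+a_4$, so it is enough to understand products of four gamma values. Such a product is a quotient of two entries of crystalline Frobenius matrices. If it is algebraic, we obtain an abelian variety $Z$ and an endomorphism $\iota$ of $H^1_\dR(Z/\Qb)$ that commutes with a quaternion order acting on the reduction of $Z$. We transport $\iota$ horizontally over a deformation of $Z$, and construct a modular form that vanishes to high order along this germ at many quotients $Z/C$. The quaternion order places some of these quotients in large clusters on a common $p$-adic polydisc, where a Schwarz lemma makes the form very small. If the order of $C$ has many prime factors, enough Galois conjugates fall into clusters to contradict the product formula.

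The last step follows the Schneider--Lang method, with denominators controlled as in the theory of $G$-functions \cite{An89}. Isogenies were used in a transcendence proof by Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP}. The action on the deformation space is the one underlying Rapoport--Zink uniformization \cite{RZ}. The use of a level with many prime factors is in the spirit of the resonance method \cite{So}.

\section{Main results}

From now on $N\geq3$ is prime to $p$, $G=(\Z/N\Z)^\times$, and $\{x\}$ is the fractional part of $x$. For $x_1,\ldots,x_n\in\frac1N\Z\setminus\Z$, put
$$
h(t)=\{tx_1\}+\cdots+\{tx_n\},\qquad t\in G.
$$
By \eqref{GrossKoblitz} and the work of Koblitz and Ogus \cite{KO}, the product of the $\Gamma_p(x_i)$ is algebraic when $h$ is invariant under multiplication by $p$. The converse is conjectural in general. We prove it in the following range.

\begin{theorem}\label{threevalues}
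Suppose that $h$ takes at most three values. Then $\Gamma_p(x_1)\cdots\Gamma_p(x_n)$ is algebraic if and only if $h(pt)=h(t)$ for all $t\in G$.
\end{theorem}

For example, if $(x_i)=(\frac17,\frac37,\frac57,\frac57)$, then $h$ takes the values $1,2,3$, and $h(t)=1$ only for $t=3$. This gives the statement in the abstract. The case $n=1$ covers $\Gamma_p(\frac13)$, $\Gamma_p(\frac14)$ and $\Gamma_p(\frac16)$.

For $x,y,x+y\in\frac1N\Z\setminus\Z$, let
$$
B_p(x,y)=\frac{\Gamma_p(x)\Gamma_p(y)}{\Gamma_p(x+y)},\qquad
\Phi_{x,y}=\big\{t\in G:\ \{tx\}+\{ty\}>1\big\}.
$$
The cases $n=3$ and $n=6$ give $p$-adic analogues of Schneider's theorem and of the two-term case of the Wolfart--W\"ustholz theorem.

\begin{corollary}
The number $B_p(x,y)$ is algebraic if and only if $p\Phi_{x,y}=\Phi_{x,y}$. Moreover, $B_p(x,y)\sim B_p(x',y')$ if and only if the function $\1_{\Phi_{x,y}}-\1_{\Phi_{x',y'}}$ is invariant under multiplication by $p$.
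\end{corollary}

Theorem \ref{threevalues} comes from a result on abelian varieties. Let $K=\Q(\zeta)\subset\Qb$, where $\zeta$ is a primitive $N$-th root of unity. For $\alpha\in K$ and $t\in G$, let $\alpha_t$ be the image of $\alpha$ under $\zeta\mapsto\zeta^t$. Let $F$ be the real subfield of $K$ and $g=[F:\Q]$. A \emph{CM type} is a subset $\Psi$ of $G$ whose complement is $-\Psi$.

Let $A/\Qb$ be an abelian variety of dimension $g$ with complex multiplication by $K$ of type $\Psi$. Then $H^1_\dR(A/\Qb)$ has a basis $(e_t)_{t\in G}$ with $\alpha^*e_t=\alpha_te_t$, and $e_t$ is holomorphic exactly when $t\in\Psi$. Fix $w\in\operatorname{Gal}(\Qb_p/\Q_p)$ lifting the $p$-th power map. The variety $A$ has good reduction $\bar A$, and the conjugate $A^w$ has type $p\Psi$ and reduction $\bar A^{(p)}$. By the Berthelot--Ogus comparison \cite{BO}, homomorphisms between reductions act on $H^1_\dR\otimes\Qb_p$. The relative Frobenius $\Fr:\bar A\to\bar A^{(p)}$ is $K$-linear, so
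$$
\Fr^*(e_{1/p}^w)=\gamma(A)\,e_1
$$
for some $\gamma(A)\in\Qb_p^\times$. We call $\gamma(A)$ the \emph{Frobenius period} of $A$. Two such varieties of the same type are $K$-linearly isogenous. So up to $\sim$ the period depends only on $\Psi$, and we denote it by $\gamma(\Psi)$.

\begin{theorem}\label{periods}
Let $\Psi,\Psi'$ be CM types. Suppose that the sets
$$
I=\Psi\setminus p\Psi,\qquad I'=\Psi'\setminus p\Psi'
$$
are disjoint and not both empty. Then $\gamma(\Psi)/\gamma(\Psi')$ is transcendental.
\end{theorem}

Section \ref{seclemmas} contains a Schwarz lemma and a combinatorial lemma. In Section \ref{secgamma} we deduce Theorem \ref{threevalues} from Theorem \ref{periods}, whose proof occupies Sections \ref{secI}--\ref{secIV}. Theorem \ref{almostall} is proved in Section \ref{secconverse}.

\section{Two auxiliary lemmas}\label{seclemmas}

We normalize $|p|=1/p$ and write $f^{[\alpha]}=\partial^\alpha f/\alpha!$.

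\begin{lemma}\label{schwarz}
Let $m,J,L,T,\Lambda$ be positive integers with $p^{\Lambda-1}\geq L$. Let $f(x_1,\ldots,x_m)$ be a power series over $\C_p$ that converges and is bounded by $1$ for $|x_i|\leq p$. Suppose that $f$ vanishes to order at least $mT$ at more than $mJ\Lambda^mL^{m-1}$ points of a product of $m$ sets of $L$ consecutive integers. Then $|f|\leq p^{-JT}$ on the closed unit polydisc.
\end{lemma}

\begin{proof}
First let $f_1$ be a series in one variable, bounded by $1$ for $|x|\leq p$. Suppose that $|f_1^{[i]}|\leq\epsilon$ for $0\leq i<T$ at $J_1$ out of $L$ consecutive integers. Apply Newton's interpolation formula with each of these nodes repeated $T$ times. Distinct nodes are at distance at least $1/L$, so by induction the divided differences of order $k$ at the nodes are bounded by $\epsilon L^k$. The $n$-th coefficient of $f_1$ is bounded by $p^{-n}$, so the remainder is bounded by $p^{-J_1T}$ on the unit disc. Thus
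\begin{equation}\label{newton}
\sup_{|x|\leq1}|f_1(x)|\leq\max\big\{p^{-J_1T},\ \epsilon L^{J_1T}\big\}.
\end{equation}

Let $V_m$ be the given set of zeros. Define $V_{i-1}\subset\Z^{i-1}$ to be the set of points with at least $J\Lambda^m$ extensions in $V_i$. Then $|V_i|\leq L|V_{i-1}|+J\Lambda^mL^{i-1}$, so $V_0$ is not empty. We claim that for $y\in V_i$ and $\alpha\in\{0,\ldots,T-1\}^i$,
$$
|f^{[\alpha]}(y,x_{i+1},\ldots,x_m)|\leq p^{-J\Lambda^iT}\qquad(|x_{i+1}|,\ldots,|x_m|\leq1).
$$
For $i=m$ the left side is zero. To pass from $i$ to $i-1$, apply \eqref{newton} in the variable $x_i$, with $J_1=J\Lambda^{i-1}$ and $\epsilon=p^{-\Lambda J_1T}$. The case $i=0$ is the lemma.
\end{proof}

The second lemma will save us from computing any Galois orbits.

\begin{lemma}\label{peeling}
Let $\delta>0$, and let $\Omega$ be a non-empty finite set partitioned into subsets called orbits. Suppose that some pairwise disjoint subsets, called clusters, cover at least $2\delta|\Omega|$ points. Then there is a non-empty union of orbits $\Omega_0$ such that every orbit $O\subset\Omega_0$ has at least $\delta|O|$ points belonging to clusters of which at least half lies in $\Omega_0$.
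\end{lemma}

\begin{proof}
Start from $\Omega_0=\Omega$, and delete orbits that violate the condition, one at a time. Suppose that nothing is left. Mark a point of a cluster if at least half of that cluster was present just before the point was deleted. By the deletion rule, fewer than $\delta|\Omega|$ points are marked. But at least half of every cluster is marked, a contradiction.
\end{proof}

\section{Gamma values as Frobenius periods}\label{secgamma}

Let $\varphi(e)=\Fr^*(e^w)$ be the $w$-semilinear Frobenius on de Rham cohomology. We need two known results, which Ogus \cite{Og} combined in a similar way.

\medskip\noindent
(H) The de Rham component $\mathbf h$ of a Hodge class of degree $2k$ on an abelian variety over $\Qb$ is defined over $\Qb$ (Deligne \cite{De}). If the variety has good reduction, then $\varphi(\mathbf h)=p^k\mathbf h$ (Blasius, Ogus and Wintenberger; see \cite{Bl}).

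\medskip\noindent
(F) Let $x,y,x+y\in\frac1N\Z\setminus\Z$, and let $\omega_{x,y}$ be the class of $v^{\{x\}-1}(1-v)^{\{y\}-1}dv$ on the Fermat curve of degree $N$. It is holomorphic exactly when $\{x\}+\{y\}<1$, and $\varphi(\omega_{x,y})$ is a non-zero algebraic multiple of $B_p(px,py)^{-1}\omega_{px,py}$ (see Coleman \cite{Co}).

\medskip
For a CM type $\Phi$, put $\epsilon_\Phi=\1_\Phi-\frac12$.

\begin{lemma}\label{monomial}
If $\sum_jn_j\epsilon_{\Phi_j}=0$ with $n_j\in\Z$, then $\prod_j\gamma(\Phi_j)^{n_j}\sim1$.
\end{lemma}

\begin{proof}
Suppose first that all $n_j=1$, so that there is an even number $2k$ of terms. Let $A_j$ have type $\Phi_j$. The $K$-line $\bigotimes_KH^1(A_j,\Q)$ in the cohomology of $\prod A_j$ has Hodge type $(k,k)$. A non-zero element has de Rham component $\sum_t a_t\bigotimes_je_t(A_j)$ with all $a_t\in\Qb^\times$. By (H),
$$
w(a_{1/p})\prod_j\gamma(A_j)=p^ka_1.
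$$
In particular $\gamma(\Phi)\gamma(-\Phi)\sim1$. Since $\epsilon_{-\Phi}=-\epsilon_\Phi$, the general case follows.
\end{proof}

\begin{lemma}\label{dictionary}
Suppose that $h-\frac n2=\kappa(\1_\Psi-\1_{\Psi'})$, where $\kappa\in\Q$ and $\Psi,\Psi'$ are CM types. If $m$ is a positive multiple of $N$ with $\kappa m\in\Z$, then
$$
\big(\Gamma_p(x_1)\cdots\Gamma_p(x_n)\big)^m\sim\big(\gamma(\Psi)/\gamma(\Psi')\big)^{\kappa m}.
$$
\end{lemma}

\begin{proof}
The classes $\omega_{tx,ty}$ span the cohomology of an isogeny factor of the Fermat Jacobian. A suitable power of this factor has complex multiplication by $K$ of type $-\Phi_{x,y}$. Hence (F) gives $\gamma(\Phi_{x,y})\sim B_p(x,y)$.

Let $x$ have exact denominator $q>1$. By telescoping and \eqref{reflection},
$$
\Gamma_p(x)^q\sim\prod_{j=1}^{q-2}\gamma(\Phi_{x,jx}),\qquad
q\Big(\{tx\}-\frac12\Big)=\sum_{j=1}^{q-2}\epsilon_{\Phi_{x,jx}}(t).
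$$
Apply this to each $x_i$ and use Lemma \ref{monomial}.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{threevalues} from Theorem \ref{periods}]
Suppose that $h(pt)=h(t)$ for all $t$, and let $f$ be the order of $p$ in $G$. Consider the list formed by the $p^jx_i$ with $0\leq j<f$ and by $f$ copies of each $-x_i$. Its $h$-function is constant, so its gamma product is algebraic by Lemma \ref{dictionary} with $\kappa=0$. By \eqref{GrossKoblitz}, $\prod\Gamma_p(x_i)$ is algebraic.

Now suppose that $h$ is not invariant under $p$. After replacing $N$ by $N(p^3-1)$, we may assume that $-1$ is not a power of $p$ in $G$. Then there is a CM type $\Theta$ with $p\Theta=\Theta$. Since $h(t)+h(-t)=n$, we can write $h-\frac n2=\kappa h_0$, where $\kappa>0$ is rational and $h_0:G\to\{-1,0,1\}$ is odd. Put
$$
\Theta_0=\Theta\cap h_0^{-1}(0),\qquad
\Psi=h_0^{-1}(1)\cup\Theta_0,\qquad \Psi'=h_0^{-1}(-1)\cup\Theta_0.
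$$
These are CM types with $\1_\Psi-\1_{\Psi'}=h_0$, so they are not both stable under $p$. If $t\in I\cap I'$, then $t\in\Psi\cap\Psi'\subset\Theta$, while $t/p\notin\Psi\cup\Psi'\supset\Theta$. This is impossible because $p\Theta=\Theta$. Theorem \ref{periods} and Lemma \ref{dictionary} now show that $\prod\Gamma_p(x_i)$ is transcendental.
\end{proof}

\section{Quotients of Frobenius periods I: a horizontal endomorphism}\label{secI}

Until the end of Section \ref{secIV}, we keep the hypotheses of Theorem \ref{periods} and assume, for a contradiction, that $\gamma(\Psi)\sim\gamma(\Psi')$.

Choose $A,A'$ of types $\Psi,\Psi'$ with an action of $\cO_K$, and polarizations whose Rosati involutions induce complex conjugation on $K$. Let
$$
X=A\times A^w,\qquad X'=A'\times A'^w,\qquad Z=X\times X',
$$
with the diagonal action of $\cO_K$. Let $\theta$ be the product polarization of $Z$.

Let $R$ be the ring of endomorphisms
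$$
b=[\alpha,\beta]=\begin{pmatrix}\alpha&-\beta\,\Ver\\ \bar\beta\,\Fr&\bar\alpha\end{pmatrix},\qquad\alpha,\beta\in\cO_K,
$$
of $\bar X$, where $\Ver$ is the Verschiebung. The same formula makes $R$ act on $\bar X'$, and hence on $\bar Z$. This action commutes with the diagonal $\cO_K$. Since $\Ver$ is adjoint to $\Fr$, the Rosati involution is $b^\dagger=[\bar\alpha,-\beta]$, and
$$
\Nrd b:=b^\dagger b=\alpha\bar\alpha+p\beta\bar\beta.
$$
So $R$ is an order in a totally definite quaternion algebra over $F$. We fix a $\Z$-basis $r_1,\ldots,r_{4g}$ of $R$.

Let $H_t$ be the $t$-eigenspace of $K$ in $H^1_\dR(X)\otimes\Qb_p$. It has the basis $e_t$ and $\tilde e_t=\Ver^*e_t$, and
\begin{equation}\label{action}
b^*e_t=\alpha_te_t-\beta_t\tilde e_t,\qquad b^*\tilde e_t=p\bar\beta_te_t+\bar\alpha_t\tilde e_t.
\end{equation}
The same formulas hold for the basis $e'_t,\tilde e'_t$ of the corresponding space $H'_t$ for $X'$. Define an endomorphism $\iota$ of $H^1_\dR(Z)\otimes\Qb_p$ by
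$$
\iota(e_1)=e_1',\qquad\iota(\tilde e_1)=\tilde e_1',
$$
and let it vanish on the other $H_t$ and on every $H'_t$.

\begin{lemma}\label{iota}
The map $\iota$ commutes with $R$ and is defined over $\Qb$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{action}. Since $\tilde e_1=p\gamma(A)^{-1}e_{1/p}^w$, the map $\iota$ sends $e_{1/p}^w$ to $\big(\gamma(A)/\gamma(A')\big)e'^w_{1/p}$. This multiplier is algebraic by our assumption.
\end{proof}

Next we deform $X$ with its polarization and its $\cO_K$-action. The Hodge filtration meets $H_t$ in a line exactly when $t\in I\cup(-I)$, and for $t\in I$ this line is spanned by $e_t$. A nearby $K$-stable Lagrangian subspace is determined by the lines
$$
\langle e_t+z_t\tilde e_t\rangle\subset H_t,\qquad t\in I,
$$
which may be chosen freely. The moduli space of PEL type with a level structure (see \cite[\S5]{Ko}) is smooth in characteristic $0$, and its period map to the variety of such subspaces is a local isomorphism. Take a connected affine neighbourhood $S_1$ of $X$ in this space, and likewise $S_2$ for $X'$.

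Put $S=S_1\times S_2$, with base point $o$ and dimension $d=|I|+|I'|>0$. It carries a polarized family $(Z_y)$ with $Z_o=Z$. The $z_t$ with $t\in I\cup I'$ are $p$-adic analytic coordinates at $o$.

After shrinking $S$, choose \'etale coordinates $u=(u_1,\ldots,u_d)$ vanishing at $o$, a basis of the bundle $H^1_\dR$, and a generator $\eta$ of the determinant $\omega$ of the Hodge bundle. Let $E$ be a number field over which the family, these choices and $\iota$ are defined, and over which $Z$ has good reduction everywhere. Let $\iota(u)$ be the formal horizontal extension of $\iota$ for the Gauss--Manin connection. Its entries lie in $E[[u]]$.

\begin{lemma}\label{nonalgebraic}
Some entry of $\iota(u)$ is transcendental over $\Qb(u)$.
\end{lemma}

\begin{proof}
Suppose not, and work over $\C$. Then the local systems defined by $H_1$ and $H_1'$ become isomorphic on a finite \'etale cover of a dense open subset of $S$. By symmetry we may assume that $\dim S_1>0$. On a general slice $S_1\times\{y\}$ the second system is constant, so the first has finite monodromy.

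The monodromy group of $H^1(X,\Q)\cong K^2$ lies in $\mathrm{GL}_2(K)$ and therefore acts faithfully on each eigenspace. So this group is finite. A finite cover of $S_1$ then has a period map to a bounded domain. Such a map is constant, whereas the period map is a local isomorphism.
\end{proof}

\section{Quotients of Frobenius periods II: modular forms}\label{secII}

Let $\mathcal A$ be the moduli stack over $\Z$ of abelian schemes of dimension $4g$ with a polarization of degree $\deg\theta$. Let $\mathcal E\to\mathcal A$ be the total space of the bundle $\operatorname{End}H^1_\dR$. Both stacks are of finite type. By the Baily--Borel theorem, $\omega$ is ample on the coarse space of $\mathcal A_\Q$. It is then ample on the coarse space of $\mathcal E_\Q$, which is affine over it.

Hence there are sections $f_0,\ldots,f_M$ of some $\omega^k$ on $\mathcal E$ that define a morphism $\mathcal E_\Q\to\mathbb P^M$ with finite fibres. On the fibres of $\mathcal E\to\mathcal A$ they are polynomials, say of degree at most $e$.

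Choose a positive multiple $\Delta$ of $2pN\deg\theta\cdot\operatorname{disc}E$ such that $S$, $o$, $u$, the family, the chosen bases and $\iota$ spread out over $\cO_E[1/\Delta]$, with $S$ smooth and $u$ \'etale. Replacing $\Delta$ by a power, we may also assume the following.

\medskip\noindent
($*$) Let $v\mid\Delta$ be a place of $E$ above a prime $\ell$. Over a finite extension of $E_v$, the family on the polydisc $|u_i|_v\leq|\Delta|_v$ extends to a polarized abelian scheme over the ring of power-bounded functions, and this scheme is constant modulo $\ell^2$. The series $\iota(u)$ converges there, and $\Delta\iota(u)$, $\Delta\eta$, $\Delta\eta^{-1}$ are integral for this model.

\medskip\noindent
Indeed, with a level structure prime to $\ell$, the variety $Z$ gives an integral point of an affine chart of a moduli scheme. The coordinates of this chart are analytic functions of $u$, so they are constant modulo $\ell^2$ on a small polydisc.

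From here to the end of Section \ref{secIV}, the constants $c_i$ and all implied constants depend only on these fixed data.

Call $\xi=(\nu,C)$ \emph{admissible} if $\nu\in\cO_F$ is totally positive and prime to $\Delta$, and $C\subset Z[\nu]$ is maximal isotropic for the Weil pairing of $\theta\nu$. Then $\theta\nu$ descends to a polarization $\theta_\xi$ of $Z/C$ of degree $\deg\theta$ \cite[\S23]{Mu}. The subgroup $C$ extends uniquely to the formal family $Z_u$ over $\Qb[[u]]$. The isogeny $Z_u\to Z_u/C$ induces isomorphisms on $H^1_\dR$ and on $\omega$, which carry $\iota(u),\eta$ to objects $\iota_\xi,\eta_\xi$ on the quotient. Define $f_{i,\xi}\in\Qb[[u]]$ by
$$
f_i(Z_u/C,\theta_\xi,\iota_\xi)=f_{i,\xi}(u)\,\eta_\xi^k.
$$
The group $\operatorname{Gal}(\Qb/E)$ acts on admissible pairs by $\sigma(\nu,C)=(\nu,\sigma C)$. As $\iota$ is defined over $E$,
\begin{equation}\label{galois}
\sigma(f_{i,\xi})=f_{i,\sigma\xi}.
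\end{equation}

\begin{lemma}\label{independent}
For each admissible $\xi$, there are $d+2$ of the series $f_{i,\xi}$ that satisfy no non-zero homogeneous polynomial relation over $\Qb$.
\end{lemma}

\begin{proof}
The subgroup $C$ extends over a finite \'etale cover $S'$ of $S$. The quotient family has injective Kodaira--Spencer map, so $S'\to\mathcal A$ has finite fibres. The same is then true of the map from the total space of $\operatorname{End}H^1_\dR$ over $S'$ to $\mathbb P^M$. By Lemma \ref{nonalgebraic}, the Zariski closure of the germ $(u,\iota(u))$ has dimension at least $d+1$. Hence so does the closure of its image $(f_{0,\xi}:\cdots:f_{M,\xi})$.
\end{proof}

\begin{lemma}\label{size}
Let $\xi=(\nu,C)$ be admissible, and suppose that all conjugates of $\nu$ are at most $\exp(B)$, where $B\geq1$. Let $T\geq D\geq2$.

\medskip\noindent
{\rm(i)} There is a positive integer $Q=Q(\nu,D,T)$ with the following property. If $\mu$ is a Taylor coefficient of total degree at most $T$ of a monomial of degree $D$ in the $f_{i,\xi}$, then $Q\mu$ is an algebraic integer whose conjugates are bounded by $\exp\big(c_1T(B+\log D)\big)$.

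\medskip\noindent
{\rm(ii)} On the polydisc $|u_j|\leq|\Delta|$ over $\C_p$, each $f_{i,\xi}$ converges and is bounded by $c_2$.
\end{lemma}

\begin{proof}
Let $n$ be the norm of $\nu$. Then $nC=0$, $(n,\Delta)=1$ and $\log n\leq gB$. We treat three kinds of places $v$.

\medskip\noindent
\emph{Archimedean places.} For a complex point $(Z_1,\theta_1,\iota_1)$ of $\mathcal E$, let $\rho$ be the length of a shortest non-zero period. With the Hodge metrics given by $\theta_1$, we have the usual bound of moderate growth
\begin{equation}\label{growth}
\|f_i(Z_1,\theta_1,\iota_1)\|\leq c_3\big(1+\|\iota_1\|+\rho^{-1}\big)^{c_3}.
\end{equation}
To see this, cover $\mathcal A(\C)$ by finitely many Siegel sets. In the standard translation-invariant frame of $H^1_\dR$, the coefficients of $f_i$ are bounded on each of them, by Koecher's principle (note that $4g\geq2$). The Hodge metric and its inverse grow polynomially in the imaginary part of the period matrix, whose entries are $O(\rho^{-2})$.

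Now let $y$ vary in a fixed small closed polydisc about $o$. The subgroup $C$ extends over it, and the period lattice of $Z_y/C$ lies in $1/n$ times that of $Z_y$. The conjugates of $\nu$ lie between $\exp(-gB)$ and $\exp(B)$. Hence $\rho^{-1}$, $\|\iota_\xi\|$ and $\|\eta_\xi\|^{-1}$ are at most $\exp(O(B))$, and so is $|f_{i,\xi}(y)|$ by \eqref{growth}. Cauchy's inequality gives $|\mu|_v\leq\exp(O(TB))$.

\medskip\noindent
\emph{Places above a prime $\ell\mid\Delta n$.} Work over a finite extension of $E_v$ over which $Z[n]$ is rational, and on the polydisc $|u_j|_v\leq|\Delta n^3|_v$. The family extends to an abelian scheme that is constant modulo $\ell^2n$. This follows from ($*$) if $\ell\mid\Delta$, and from the model over $\cO_E[1/\Delta]$ if $\ell\mid n$.

Every $P\in Z[n]$ extends to an $n$-torsion section. Indeed, by smoothness there is a section $P_1\equiv P\pmod{\ell^2n}$. The logarithm identifies the sections congruent to $0$ modulo $\ell^2$ with $\ell^2\operatorname{Lie}$. So $nP_1=nP_2$ for some $P_2\equiv0\pmod{\ell^2}$. Then $P_1-P_2$ is $n$-torsion, and it equals $P$ at $u=0$ because the kernel of reduction modulo $\ell^2$ is torsion-free.

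Also, $\iota(u)$ converges on this polydisc and $\Delta\iota(u)$ is integral, by ($*$) or by Taylor's formula for the connection. Thus $f_{i,\xi}$ converges there. At each point $y$, the quotient $Z_y/C$ has good reduction, and the isogeny induces a map of integral de Rham lattices whose cokernel is killed by $n$. Hence $\Delta n\iota_\xi$ and $\Delta\eta_\xi^{-1}$ are integral. Since $f_i$ is defined over $\Z$,
$$
|f_{i,\xi}(y)|_v\leq|\Delta n|_v^{-e-k}.
$$
This proves (ii). By Cauchy's inequality, $(\Delta n^3)^T(\Delta n)^{(e+k)D}\mu$ is integral at $v$.

\medskip\noindent
\emph{Places above a prime $\ell\nmid\Delta n$.} The family is an abelian scheme over $\cO_v[[u]]$ and the isogeny is \'etale. So $f_{i,\xi}$ is a polynomial of degree at most $e$ in the entries of $\iota(u)$, whose coefficients are $v$-integral power series.

Write $\iota(u)=W(u)\iota W(u)^{-1}$, where $W$ is the matrix of horizontal sections with $W(0)=1$. By Taylor's formula, $W^{\pm1}$ is integral in degrees below $\ell$. We now use Dwork's trick \cite[\S3]{Ka73}. The place $v$ is unramified over $\ell$; let $\phi$ be the Frobenius of $\cO_v$. The crystalline Frobenius for the lift $u_j\mapsto u_j^\ell$ is a matrix $\mathsf F(u)$ such that $\mathsf F$ and $\ell\mathsf F^{-1}$ are integral and
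$$
W(u)=\mathsf F(u)\,W^\phi(u^\ell)\,\mathsf F(0)^{-1}.
$$
By induction, $\ell^jW^{\pm1}$ is integral in degrees below $\ell^{j+1}$. So a coefficient of degree $m$ becomes integral after multiplication by $L_m=\operatorname{lcm}(1,\ldots,m)$, where $L_0=1$.

Each term of $\mu$ involves at most $2eD$ such coefficients, and the $i$-th largest of their degrees is at most $T/i$. We may therefore take
$$
Q=(\Delta n^3)^T(\Delta n)^{(e+k)D}\prod_{i=1}^{2eD}L_{\lfloor T/i\rfloor}.
$$
Since $\log L_m\ll m$, we have $\log Q\ll T(B+\log D)$, and (i) follows.
\end{proof}

\section{Quotients of Frobenius periods III: clusters of isogenies}\label{secIII}

Fix an integer $\kappa\geq1$ so large that
$$
U=\{|z_t|\leq|p|^\kappa:\ t\in I\cup I'\}
$$
is a coordinate polydisc contained in the polydisc of Lemma \ref{size}(ii). We also require every element of $p^\kappa R$ to lift to an endomorphism of $Z$ modulo $p$. This is possible by Drinfeld's rigidity lemma \cite[\S1.1]{Ka81}. Put $\Delta_1=p^\kappa\Delta$ and $U_1=\{|z_t|\leq|\Delta_1|\}$.

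For $b=[\alpha,\beta]\in1+\Delta_1R$, define $y\mapsto by$ on $U$ by
\begin{equation}\label{moebius}
z_t\longmapsto\frac{\alpha_tz_t+\beta_t}{\bar\alpha_t-p\bar\beta_tz_t}.
\end{equation}
This is an isometric automorphism of both $U$ and $U_1$. We identify the prime-to-$p$ torsion of every $Z_y$, $y\in U$, with that of $\bar Z$.

If $a=(\nu,C)$ is admissible, then so is
$$
a^b=(\nu\Nrd b,\ b^{-1}C).
$$
Indeed, $\Nrd b\equiv1\pmod\Delta$, and $b^{-1}C$ is the kernel of an isogeny $\bar Z\to\bar Z/C$ that pulls $\theta_a$ back to $\theta\nu\Nrd b$. For a homogeneous polynomial $P$, write $P_\xi=P(f_{0,\xi},\ldots,f_{M,\xi})$.

\begin{lemma}\label{functional}
We have $|P_{a^b}(y)|=|P_a(by)|$ for all $y\in U(\Qb_p)$.
\end{lemma}

\begin{proof}
By ($*$), the family over $U$ is constant modulo $p$. So the crystalline identification of $H^1_\dR(Z_y)$ with $H^1_\dR(Z)$ is parallel transport. By \eqref{action} and \eqref{moebius}, $(b^\dagger)^*$ sends the Hodge line at $y$ to the Hodge line at $by$, in $H_t$ for $t\in I$ and in $H'_t$ for $t\in I'$. Since $b^\dagger b\in F$, it follows that $b^*$ sends the whole Hodge filtration at $by$ to the one at $y$.

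The theorems of Serre--Tate and Grothendieck--Messing \cite{Me} say that a homomorphism modulo $p$ lifts when its action on the crystal respects the Hodge filtrations. Thus $b$ lifts to an isogeny $Z_y\to Z_{by}$, which has degree prime to $p$ and acts on cohomology as $b^*$. It induces an isomorphism
$$
Z_y/b^{-1}C\cong Z_{by}/C.
$$
This respects the polarizations, as one checks on cohomology. It matches $\iota_{a^b}$ with $\iota_a$ by Lemma \ref{iota}. It matches $\eta_{a^b}$ with $\eta_a$ up to a unit, because the isogeny is \'etale and $\eta$ has constant absolute value on $U$. The lemma follows since $P$ is homogeneous.
\end{proof}

Let $Y$ be a large integer and $s=8g$. By the Chebotarev density theorem, there is a set $\cP$ of $2r$ prime ideals $\lambda$ of $F$, with $r\asymp Y/\log Y$, such that each $\lambda$ splits in $K$, has prime norm $\ell_\lambda\in[Y,2Y]$, and has a totally positive generator $\pi_\lambda$. Multiplying by squares of units, we may assume that all conjugates of $\pi_\lambda$ are $\asymp Y^{1/g}$. For $\Sigma\subset\cP$, put $\pi_\Sigma=\prod_{\lambda\in\Sigma}\pi_\lambda$.

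The ring $R/\lambda R$ is isomorphic to $M_2(\mathbb F_{\ell_\lambda})$, so it has $\ell_\lambda+1$ maximal left ideals $\mathfrak a$. Let $X[\mathfrak a]\subset X[\lambda]$ be the subgroup killed by $\mathfrak a$. It is stable under $\cO_K$, and its annihilator is $\mathfrak a$. It is also maximal isotropic. Indeed, $\mathfrak a$ is generated by an idempotent $\mathsf e$ with $\mathsf e^\dagger=1-\mathsf e$, so $\ker\mathsf e=\operatorname{im}\mathsf e^\dagger=(\ker\mathsf e)^\perp$. The same holds for $X'$.

By a \emph{$\Sigma$-ideal} we mean a choice $\mathfrak a=(\mathfrak a_\lambda)_{\lambda\in\Sigma}$ of such maximal left ideals. We then write $X[\mathfrak a]=\bigoplus X[\mathfrak a_\lambda]$.

\begin{lemma}\label{generators}
There is a finite set $\mathcal F\subset\cO_F\setminus\{0\}$, independent of $Y$, with the following property. If $|\Sigma_1|=s$ and $\mathfrak m$ is a $\Sigma_1$-ideal, then there is an element
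$$
b(\mathfrak m)=1+\Delta_1(x_1r_1+\cdots+x_{4g}r_{4g}),\qquad x_i\in\Z,\quad x_i\ll Y^4,
$$
that generates each $\mathfrak m_\lambda$ and has $\Nrd b(\mathfrak m)\in\mathcal F\pi_{\Sigma_1}$.
\end{lemma}

\begin{proof}
The left ideal $\mathfrak M\subset R$ defined by the $\mathfrak m_\lambda$ has index at most $(2Y)^{16g}$. By Minkowski's theorem it contains some $b_0\neq0$ with coordinates $O(Y^4)$. Then $\Delta_1Rb_0\subset\mathfrak M$ is a lattice of full rank with a basis of size $O(Y^4)$. Take an element of $\mathfrak M\cap(1+\Delta_1R)$ and reduce it modulo this lattice. This gives $b$ of the required size.

Its reduced norm is non-zero, is divisible by $\pi_{\Sigma_1}$, and has conjugates $O(Y^8)$. As the conjugates of $\pi_{\Sigma_1}$ are $\asymp Y^8$, the quotient lies in a fixed finite set. In particular $\lambda^2\nmid\Nrd b$ when $Y$ is large. So $b$ is non-zero modulo $\lambda$, and it generates $\mathfrak m_\lambda$.
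\end{proof}

Fix one $b(\mathfrak m)$ for each $\mathfrak m$. Let $\Omega$ be the set of admissible pairs $(\epsilon\pi_\Sigma,\,C_1\times C_2)$, where $\epsilon\in\mathcal F$, $|\Sigma|=r$, and $C_1\subset X$, $C_2\subset X'$ are stable under $\cO_K$. This set is stable under $\operatorname{Gal}(\Qb/E)$.

Let $|\Sigma_0|=r-s$, and let $\mathfrak a,\mathfrak a'$ be $\Sigma_0$-ideals with $\mathfrak a_\lambda\neq\mathfrak a'_\lambda$ for every $\lambda\in\Sigma_0$. The pair $a=(\pi_{\Sigma_0},X[\mathfrak a]\times X'[\mathfrak a'])$ is admissible. Define its \emph{cluster} to be
$$
\mathcal C_a=\big\{a^{b(\mathfrak m)}:\ \Sigma_1\subset\cP\setminus\Sigma_0,\ |\Sigma_1|=s,\ \mathfrak m\text{ a $\Sigma_1$-ideal}\big\}\subset\Omega.
$$

\begin{lemma}\label{clusters}
The map $(a,\mathfrak m)\mapsto a^{b(\mathfrak m)}$ is injective, and
$$
\log|\Omega|\ll Y,\qquad|\mathcal C_a|\gg\frac{Y^{16g}}{(\log Y)^s},\qquad\sum_a|\mathcal C_a|\gg\frac{|\Omega|}{(\log Y)^s}.
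$$
\end{lemma}

\begin{proof}
Let $b=b(\mathfrak m)$. The $\lambda$-part of the subgroup in $a^b$ is
$$
X[\mathfrak m_\lambda]\times X'[\mathfrak m_\lambda]\quad(\lambda\in\Sigma_1),\qquad
X[\mathfrak a_\lambda b]\times X'[\mathfrak a'_\lambda b]\quad(\lambda\in\Sigma_0).
$$
The two ideals agree in the first case and differ in the second. So $a^b$ determines $\Sigma_1$ and $\mathfrak m$, then $b$, and then $a$. In particular $|\mathcal C_a|\geq\binom rsY^s$, which is the second estimate.

If $\lambda\cO_K=\mathfrak L\bar{\mathfrak L}$, then $X[\mathfrak L]$ and $X[\bar{\mathfrak L}]$ are isotropic planes over $\mathbb F_{\ell_\lambda}$ that are dual to each other. An $\cO_K$-stable maximal isotropic subgroup of $X[\lambda]$ is determined by its intersection with $X[\mathfrak L]$, so there are $\ell_\lambda+3$ of them. The $\epsilon$-part allows only a bounded number of choices. Hence
$$
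|\Omega|\ll\sum_{|\Sigma|=r}\ \prod_{\lambda\in\Sigma}(\ell_\lambda+3)^2\ll\sum_{|\Sigma|=r}\ \prod_{\lambda\in\Sigma}\ell_\lambda(\ell_\lambda+1),
$$
where the last step uses $r\ll Y$. This gives $\log|\Omega|\ll r\log Y\ll Y$. On the other hand, by injectivity,
$$
\sum_a|\mathcal C_a|\geq\binom rs(2Y)^{-s}\sum_{|\Sigma|=r}\ \prod_{\lambda\in\Sigma}\ell_\lambda(\ell_\lambda+1),
$$
which is the third estimate.
\end{proof}

\section{Quotients of Frobenius periods IV: the auxiliary form}\label{secIV}

\begin{proof}[Proof of Theorem \ref{periods}]
Let $Y$ be sufficiently large. By Lemma \ref{clusters}, we may apply Lemma \ref{peeling} with $\delta=1/Y$ to the Galois orbits and the clusters in $\Omega$. We obtain a non-empty Galois-stable set $\Omega_0\subset\Omega$. Call $\xi\in\Omega_0$ \emph{good} if it belongs to a cluster of which at least half lies in $\Omega_0$. Every Galois orbit $O\subset\Omega_0$ contains at least $|O|/Y$ good points.

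Fix $\xi_0\in\Omega_0$, and select $d+2$ indices $i$ as in Lemma \ref{independent} for $\xi_0$. Let $D=c_4|\Omega|$, where $c_4$ is a large integer. We seek a homogeneous polynomial $P\neq0$ of degree $D$ in the selected variables, with coefficients in $\Z$, such that
\begin{equation}\label{siegel}
\operatorname{ord}_oP_\xi\geq D\qquad(\xi\in\Omega_0).
\end{equation}
There are at least $D^{d+1}/(d+1)!$ unknowns. By \eqref{galois}, the conditions \eqref{siegel} and all their conjugates over $\Q$ amount to at most $2[E:\Q]\,|\Omega|D^d$ real linear equations. For large $c_4$ this is at most half the number of unknowns.

For $\xi\in\Omega$, Lemma \ref{size} applies with $B\ll Y$, and $\log D\ll Y$. After multiplication by $Q(\nu,D,D)$, our linear forms therefore have algebraic integer coefficients whose conjugates are at most $\exp(O(DY))$. By the box principle, there is a $P\neq0$ with coefficients at most $\exp(O(DY))$ at which all conjugates of these forms have absolute value less than $1$. The forms then vanish, and \eqref{siegel} holds.

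Put $T=\min_{\xi\in\Omega_0}\operatorname{ord}_oP_\xi$. Since $P_{\xi_0}\neq0$, we have $D\leq T<\infty$. Choose a Galois orbit $O\subset\Omega_0$ and a monomial in $u$ of degree $T$ whose coefficient $\mu_\xi$ in $P_\xi$ is non-zero for $\xi\in O$. All points of $O$ have the same $\nu$; let $Q=Q(\nu,D,T)$. By \eqref{galois} and Lemma \ref{size}(i),
$$
\mathcal N=\prod_{\xi\in O}Q\mu_\xi
$$
is a non-zero element of $\cO_E$ whose conjugates are at most $\exp(O(TY|O|))$. By the product formula, its $p$-adic absolute value satisfies
\begin{equation}\label{lower}
\log|\mathcal N|\geq-c_5TY|O|.
\end{equation}

Now let $\xi\in O$ be good, say $\xi\in\mathcal C_a$. By Lemma \ref{size}(ii), $|P_a|\leq c_2^D$ on $U$. If $a^b\in\mathcal C_a\cap\Omega_0$, then $P_a$ vanishes to order at least $T$ at the point $bo$, by Lemma \ref{functional}.

Write $b(x)=1+\Delta_1\sum x_ir_i=[\alpha(x),\beta(x)]$. The point $b(x)o$ has coordinates $z_t=\beta(x)_t/\bar\alpha(x)_t$, and these formulas define an analytic map from the polydisc $|x_i|\leq p$ to $U$. The function $x\mapsto P_a(b(x)o)$ thus vanishes to order at least $T$ at $\gg L^{4g}/(\log Y)^s$ integer points of a cube of side $L\asymp Y^4$. Apply Lemma \ref{schwarz} with $m=4g$, $J=Y^3$ and $\Lambda\ll\log Y$. We get
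\begin{equation}\label{small}
|P_a(b(x)o)|\leq c_2^D\,p^{-Y^3\lfloor T/4g\rfloor}\qquad(|x_i|\leq1).
\end{equation}

Since $p$ is unramified in $K$, the $4g$ linear forms $(\alpha(x)_t-1)/\Delta_1$ and $\beta(x)_t/\Delta_1$, $t\in G$, have a unit determinant. Since $I\cap I'=\emptyset$, the $d$ coordinates of $U$ correspond to distinct elements $t$. So $x\mapsto b(x)o$ maps the unit polydisc \emph{onto} $U_1$, and \eqref{small} bounds $P_a$ on all of $U_1$. By Lemma \ref{functional}, the same bound holds for $P_\xi$ on $U_1$.

The set $U_1$ contains a fixed polydisc in the coordinates $u$. Cauchy's inequality therefore gives
$$
\log|\mu_\xi|\leq-c_6TY^3,\qquad c_6>0,
$$
for every good $\xi\in O$. For the other $\xi\in O$ we use $|Q\mu_\xi|\leq1$. Hence
$$
\log|\mathcal N|\leq-c_6TY^2|O|.
$$
This contradicts \eqref{lower} when $Y$ is large.
\end{proof}

\section{The converse of the Gross--Koblitz theorem for almost all numerators}\label{secconverse}

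It remains to count the quadruples that satisfy the criterion of Theorem \ref{threevalues}. We use odd Dirichlet characters, as Koblitz and Rohrlich \cite{KR} did for the CM types of Fermat curves. For an odd character $\chi$ modulo $N$, induced by the primitive character $\chi^*$, put
$$
\mathsf B(\chi)=\sum_{t\in G}\chi(t)\Big\{\frac tN\Big\}=-L(0,\chi^*)\prod_{\ell\mid N}\big(1-\chi^*(\ell)\big).
$$

\begin{lemma}\label{characters}
The proportion $\delta_N$ of odd characters modulo $N$ with $\mathsf B(\chi)=0$ tends to $0$ as $N\to\infty$. If $N$ is prime, then $\delta_N=0$.
\end{lemma}

\begin{proof}
We have $L(0,\chi^*)\neq0$, which settles the prime case. In general, let $N=\ell^jN'$ with $j\geq1$ and $\ell\nmid N'$, and let $m$ be the order of $\ell$ modulo $N'$. The condition $\chi^*(\ell)=1$ holds for a proportion $1/(m\ell^{j-1}(\ell-1))$ of all characters. Now $N'\leq\ell^m$, so
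$$
\log N\leq(j+m)\log\ell\leq2m\ell^{j-1}\log\ell.
$$
It follows that
$$
\delta_N\leq\frac4{\log N}\sum_{\ell\mid N}\frac{\log\ell}{\ell-1}\ll\frac{\log\log N}{\log N}.
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{almostall}]
Enlarging $c(\varepsilon)$, we may assume that $\delta_N<1/14$. Let $\mathcal S\subset G$ be the set to be counted. By the Cauchy--Schwarz inequality, there are at least $|\mathcal S|^4/N$ quadruples with
$$
a_1,a_2\in\mathcal S,\qquad a_3,a_4\in-\mathcal S,\qquad a_1+a_2+a_3+a_4\equiv0\pmod N.
$$
Fix one of them, and let $x_i=a_i/N$. The product of the $\Gamma_p(x_i)$ is algebraic by \eqref{reflection}, and $h$ takes values in $\{1,2,3\}$. So $h(pt)=h(t)$ by Theorem \ref{threevalues}. Summing against an odd character $\chi$, we find
$$
\big(1-\chi(p)\big)\,\mathsf B(\chi)\sum_{i=1}^4\overline{\chi(a_i)}=0.
$$

For $v\in G$, the proportion of odd characters with $\chi(v)=1$ is either $0$ or the reciprocal of the order of $v$. Since $p\not\equiv1\pmod N$, we conclude that $\sum\chi(a_i)=0$ for a proportion at least $\frac12-\delta_N>\frac37$ of the odd characters.

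Four complex numbers of absolute value $1$ with sum zero form two opposite pairs. Hence for some $j\in\{2,3,4\}$, more than a seventh of the odd characters satisfy $\chi(-a_j/a_1)=1$. Thus $-a_j/a_1$ has order at most $6$ in $G$.

Let $W_N$ be the number of elements of $G$ of order at most $6$. The quadruple is determined by $j$, $a_1$, $a_j/a_1$ and one further entry. Therefore
$$
\frac{|\mathcal S|^4}{N}\leq3W_N|\mathcal S|^2,\qquad\text{that is,}\qquad|\mathcal S|\leq\sqrt{3W_NN}.
$$
By the Chinese remainder theorem, $W_N\ll\prod_{\ell\mid N}6\ll_\varepsilon N^\varepsilon$. If $N$ is prime, then $G$ is cyclic and $W_N\leq12$, which gives $|\mathcal S|\leq6\sqrt N$.
\end{proof}

\end{document}
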